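\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf P}\newcommand{\bE}{\mathbf E}\newcommand{\bM}{\mathbf M}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\bn}{\mathbf n}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\uS}{\underline S}\newcommand{\jj}{\langle j\rangle}

\begin{document}
\title{Limit theorems for divisors in short and long intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H(x,y,z)$ count the integers up to $x$ with a divisor in $(y,z]$. Ford determined its order of magnitude and asked for an asymptotic formula. For $y\le\sqrt x$ we give one on the whole range between the very short and the very long intervals, where formulas were known. For short intervals we also count asymptotically the integers with exactly $r$ such divisors. The divisors are treated as a weakly subcritical population in the random environment formed by the prime factors. The main tool is a limit theorem for functionals of the two ends of a conditioned random walk.
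\end{abstract}

\begin{small}
\noindent\emph{MSC 2020 subject classifications.} Primary 11N25, Secondary 60G50, 60F05\\
\emph{Key words and phrases.} Divisors, random environment, conditioned random walk, change of measure, subset sums, Poisson approximation
\end{small}

\section{Introduction and main results}

For $n\in\mathbb N$ and $e<y<z$ let $\tau(n;y,z)$ be the number of divisors of $n$ in $(y,z]$, and let
\begin{align*}
H(x,y,z)&:=\#\{n\le x:\tau(n;y,z)\ge1\},\\
H_r(x,y,z)&:=\#\{n\le x:\tau(n;y,z)=r\}.
\end{align*}
We describe the interval by the parameters
\[
L:=\log y,\qquad \eta:=\log(z/y)=:L^{-b},\qquad u:=\eta/L,\qquad k_0:=\log_2(1/u),
\]
where $\log_2$ is the logarithm to base two. Further let
\[
Q(\lambda):=\lambda\log\lambda-\lambda+1,\qquad G(b):=Q\Big(\frac{1+b}{\log2}\Big),\qquad \delta:=G(0)=0.086\ldots
\]

The size of $H$ is governed by a random walk. Group the primes up to $y^2$ into blocks on which $\log p$ varies by a factor two, starting with the largest. If $n$ has $\xi_j$ prime factors in block $j$, put $S_j:=\sum_{i\le j}(\xi_i-1)$. The first $j$ blocks produce $2^{j+S_j}$ divisors. Roughly a fraction $2^{-j}$ of them are so close to $y$ that smaller primes may still carry them into $(y,z]$. These candidates resemble a population with conditional mean $2^{S_j}$. Since $\xi_j$ has mean about $\log 2$, the population is subcritical, and $H/x$ plays the role of its survival probability.

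The study of $H$ goes back to Besicovitch \cite{be} and Erd\H os \cite{er}. After work of Tenenbaum \cite{t2}, its order was found by Ford \cite[Theorem 1]{f1}. Write $b=\log4-1+\Xi/\sqrt{\log L}$. Then for large $y\le\sqrt x$ and $z\ge y+1$
\begin{equation}\label{ford}
\frac{H(x,y,z)}x\asymp
\begin{cases}
\eta, & \Xi\ge0,\\
b\,L^{-G(b)}/\max(1,-\Xi), & \Xi\le0,\ z\le2y,\\
u^\delta(\log(2/u))^{-3/2}, & 2y\le z\le y^2,\\
1,& z\ge y^2.
\end{cases}
\end{equation}
Ford posed the problem of strengthening this to an asymptotic formula. Such formulas are known at the two extremes. For $u\gg1$ only the large prime factors matter, see \cite{t1}. At the other end, by \cite{t2},
\begin{equation}\label{ten}
H(x,y,z)\sim\eta x\qquad\text{if } y\to\infty,\ z-y\to\infty,\ z\le\sqrt x,\ \Xi\to\infty,
\end{equation}
and Hall \cite[Chapter 7]{ha} obtained a Gaussian transition for slowly growing $|\Xi|$.

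The closest recent work is that of Green and Sawhney \cite{gs}. They prove an asymptotic formula, with a periodic factor, for the limiting probability that a random permutation fixes a set of given size, and they announce one for the multiplication table. Both problems correspond to intervals with $\eta\asymp1$. Here we treat all lengths between the two extremes, in particular $z/y\to1$ and $z/y\to\infty$. All limits are taken along a sequence of triples $(x,y,z)$ with the following properties.

\paragraph{Assumption A1.} \emph{$y\to\infty$, $y\le\sqrt x$ and $L^{-2}\le\eta=o(L)$.}

\paragraph{Assumption A2.} \emph{The quantities $\eta$, $b$, $\log x/\log y$ and $\log(x/(yz))/\max(1,\eta)$ have limits, finite or infinite. The first three are denoted by $\eta_\infty$, $b_\infty$ and $w$.}

\paragraph{Remark.} Every sequence has a subsequence fulfilling A2, so this assumption merely names the parameters on which the answer depends. The case $w=\infty$ covers the natural densities. \hfill$\Box$\medskip

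Define $\beta$ by $2^\beta=(1+\max(b_\infty,0))/\log2$. Thus $\beta<1$ if and only if $b_\infty<\log4-1$. In Section 3 we construct a measure $\fm$ on $(0,\infty)$ which depends only on the limits in A2, and only on $b_\infty$ and $w$ if $\eta_\infty=0$. It gives rise to the functions of period one
\begin{align*}
F(\theta)&:=\sum_{k\in\mathbb Z}2^{\beta(\theta-k)}\int\big(1-\exp(-2^{k-\theta}v)\big)\,\fm(dv),\\
F_r(\theta)&:=\sum_{k\in\mathbb Z}2^{\beta(\theta-k)}\int\frac{(2^{k-\theta}v)^r}{r!}\exp(-2^{k-\theta}v)\,\fm(dv).
\end{align*}

We begin with short intervals.

\begin{theorem}\label{th1}
Assume A1, A2, $\eta\to0$ and $b_\infty<\log4-1$. Then $F$ is finite, positive and continuous, and
\[
H(x,y,z)\sim F(k_0)\,\frac{b\,x}{L^{G(b)}\sqrt{\log L}}.
\]
\end{theorem}

From the threshold $\log 4-1$ on, the periodic factor is absent. No condition on the speed of approach to the threshold is needed.

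\begin{theorem}\label{th2}
Assume A1, A2 and $b_\infty\ge\log4-1$. Then
\[
H(x,y,z)\sim\frac{\eta x}{L^2}\sum_{0\le k\le k_0}\frac{(2\log L)^k}{k!}.
\]
\end{theorem}

The third theorem covers all remaining cases.

\begin{theorem}\label{th3}
Assume A1, A2 and $0<\eta_\infty\le\infty$. Then $F$ is finite, positive and continuous, and
\[
H(x,y,z)\sim F(k_0)\,\frac{x\,u^\delta}{(\log(1/u))^{3/2}}.
\]
\end{theorem}

In short intervals the number of divisors follows a mixed Poisson law. For $r\ge2$ this persists far beyond the threshold. To our knowledge even the order of $H_r$ was unknown for $r\ge 2$ and $\log4-1\le b_\infty<\log16-1$.

\begin{theorem}\label{th4}
Assume A1, A2 and $\eta\to0$. Let $r=1$ and $b_\infty<\log4-1$, or let $r\ge2$ be fixed and $b_\infty<\log16-1$. Then $F_r$ is finite, positive and continuous, and
\[
H_r(x,y,z)\sim F_r(k_0)\,\frac{b\,x}{L^{G(b)}\sqrt{\log L}}.
\]
\end{theorem}

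\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{th1},
\[
\limsup\Big|\frac{H_1(x,y,z)}{H(x,y,z)}-\log_2\frac{1+b}{\log2}\Big|<10^{-6}.
\]
\end{corollary}

We obtain no error terms, and we do not decide whether $F$ and $F_r$ can be constant. For earlier bounds on $H_r$ see \cite{f1}. The order of the number of integers with at least $r$ divisors in $(y,2y]$, uniformly in a wide range of $r$, is given in \cite{fgp}.

The method is that of Afanasyev, B\"oinghoff, Kersting and Vatutin \cite{abkv} for weakly subcritical branching processes in random environment. One tilts the walk and decomposes it at its minimum. The relevant paths are high except near their two ends, and these ends become independent. A functional therefore converges as soon as it stabilizes at each end separately. In \cite{abkv} the start contributes a martingale limit and the end a monotone limit. The same happens here: the large primes give a random density $W$, and the small primes give a factor $V$ which accounts for clustered divisors. In contrast to \cite{abkv}, the walk must be allowed to end at any height up to the order of its length, and there is no branching property. The latter is replaced by a Poisson approximation for subset sums, proved by a moment method in the spirit of Erd\H os and Hall \cite{eh}. The importance of the barrier for the walk was discovered by Ford \cite{f1}. The description of the hitting probability as $1-e^{-\kappa VW}$, and with it the shape of $F$, was found for permutations in \cite{gs}; no result of that paper is used.

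Section 2 contains the probabilistic tools, and Section 3 applies them to divisors.

\section{Some limit theorems for random walks and subset sums}

This section does not refer to integers. The letters $C,c$ denote positive constants which may change from line to line.

\paragraph{2.1 Estimates for bridges.}
For $b\ge0$ let $\bP_b$ be the law of independent Poisson variables $\xi_1,\xi_2,\ldots$ with mean $1+b$, and let $S_j:=\sum_{i\le j}(\xi_i-1)$. The law $\bP_{J,m}$ of $\xi=(\xi_1,\ldots,\xi_J)$ given $S_J=m$ does not depend on the mean. It is the law of the occupation numbers of $J+m$ balls thrown into $J$ boxes. Put
\[
\uS:=\min_{0\le j\le J}S_j,\qquad q_J(s,s'):=\bP_{J,s'-s}\{\uS\ge-s\},\qquad s,s'\in\mathbb N_0 .
\]

We quote two results. By \cite[Theorem 1]{f2}, uniformly for $n:=J+s'-s\ge1$,
\begin{equation}\label{smir}
q_J(s,s')=1-e^{-2(s+1)(s'+1)/n}+O\Big(\frac{s+s'+2}n\Big).
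\end{equation}
(After a reflection, $q_J(s,s')$ is the probability that for all $i$ the $i$-th of $n$ uniform order statistics is at least $(i-s'-1)/J$.) It follows that
\begin{equation}\label{qb}
q_J(s,s')\le C\,\frac{(s+1)(s'+1)}{J+1},
\end{equation}
this being trivial for $s\ge J/2$. Secondly, by \cite[Proposition 4.1]{cc} and the local limit theorem,
\begin{equation}\label{cc}
J\,q_J(s,s')\to(s+1)\,\mathsf v(s')\qquad\text{for fixed }s,s' .
\end{equation}
Here $\mathsf v$ is the renewal function of the weak ascending ladder heights under $\bP_0$. It is positive, non-decreasing and harmonic for $-S$ killed on leaving $\mathbb N_0$. The function $s+1$ has the same properties for $S$.

\begin{lemma}\label{l21}
If $s$ is fixed, $s'\to\infty$ and $s'=o(J)$, then $q_J(s,s')\sim2(s+1)s'/J$.
\end{lemma}

\begin{proof}
Fix $l$ and let $A_l:=\{\min_{j\le l}S_j\ge-s\}$. Then
\[
q_J(s,s')=\bE_{J,s'-s}[q_{J-l}(s+S_l,s');A_l].
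\]
The law of $(\xi_1,\ldots,\xi_l)$ tends to its law under $\bP_0$, with bounded moments. By \eqref{smir} and \eqref{qb} every limit point of $Jq_J(s,s')/s'$ lies within $C\bP_0\{A_l\}$ of $2\bE_0[s+1+S_l;A_l]=2(s+1)$. Let $l\to\infty$.
\end{proof}

For $0\le j\le J$ define
\[
\jj:=\min(j,J-j),\qquad Y_j:=1+\sum_{l=1}^J\xi_l\,2^{-|l-j|/2},\qquad \Theta:=Y_0^2\min_{0\le j\le J}2^{S_j}Y_j .
\]

\begin{lemma}\label{l22}
Let $a\in\mathbb N_0$. For $-J/2\le m\le10J$, $s\ge\max(0,-m)$, $\ell\ge0$ and $0\le i,j\le J$,
\[
\bE_{J,m}[Y_i^a;\ \uS\ge-s,\ s+S_j\le\ell]\le C_a\,\frac{(s+1)(s+m+1)}J\,\frac{(\ell+1)^3}{(\jj+1)^{3/2}}.
\]
\end{lemma}

\begin{proof}
For $a=0$ we allow $m\ge-3J/4$. The left side then equals
\[
\sum_{0\le\ell'\le\ell}\bP_{J,m}\{s+S_j=\ell'\}\,q_j(s,\ell')\,q_{J-j}(\ell',s+m).
\]
The variable $S_j+j$ is binomial with variance at least $c\jj$, so its point probabilities are at most $C(\jj+1)^{-1/2}$. Now apply \eqref{qb}.

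For $a\ge1$ we may assume $J\ge4a$. Jensen's inequality gives $Y_i^a\le C+C\sum_l2^{-|l-i|/2}(\xi_l)_a$, where $(\cdot)_a$ is the falling factorial. With $e_l$ the $l$-th unit vector,
\[
\bE_{J,m}[(\xi_l)_a\Phi(\xi)]=(J+m)_aJ^{-a}\,\bE_{J,m-a}[\Phi(\xi+ae_l)]
\]
for every function $\Phi$. If $\xi+ae_l$ lies in our event, then $\xi$ lies in the event with parameters $s+a$ and $\ell+a$. This reduces the claim to the case $a=0$.
\end{proof}

\begin{corollary}\label{c23}
Let $0<\alpha<1$. For $-J/2\le m\le10J$, $\kappa>0$ and $s\ge0$,
\begin{align*}
\bE_{J,m}[\min(\Theta,\kappa Y_0^2)]&\le C_\alpha\min(1,\kappa^\alpha)(1+m^+)/J,\\
\bE_{J,m}[\Theta;\uS<-s]&\le C\,2^{-s/2}(1+m^+)/J .
\end{align*}
\end{corollary}

\begin{proof}
We decompose at a time of minimum. As $Y_0^2Y_j\le Y_0^3+Y_j^3$, Lemma \ref{l22} with $\ell=0$ gives
\[
\sum_j\bE_{J,m}[Y_0^2Y_j;\ \uS=S_j=-s]\le C(s+1)^2(1+m^+)/J .
\]
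Multiply by $\min(2^{-s},\kappa)\le\min(1,\kappa^\alpha)2^{-(1-\alpha)s}$, respectively by $2^{-s}$, and sum over the possible values of the minimum.
\end{proof}

\paragraph{2.2 The measures $\bM^+$ and $\bM^-$.}
For events $A$ depending on $\xi_1,\ldots,\xi_l$ let
\begin{align*}
\bM_s^+(A)&:=\bE_0\big[s+1+S_l;\ A,\ \min_{j\le l}S_j\ge-s\big],\\
\bM_s^-(A)&:=\bE_0\big[\mathsf v(s-S_l);\ A,\ \max_{j\le l}S_j\le s\big].
\end{align*}
By harmonicity this defines finite measures on $\mathbb N_0^{\mathbb N}$. They are unnormalized versions of the Doob transforms used in \cite{abkv}. They increase with $s$, so $\bM^\pm:=\lim_s\bM_s^\pm$ are measures, too.

Now let $J\to\infty$, with $m\le 10J$ depending on $J$. We define a normalization $\varrho$ and a measure $\bM$ on pairs of sequences in three cases:
\begin{enumerate}
\item[(i)] if $m$ is constant, $\varrho:=1/J$ and $\bM:=\bM^+\otimes\bM^-$;
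\item[(ii)] if $m\to\infty$ and $m/J\to0$, $\varrho:=m/J$ and $\bM:=2\,\bM^+\otimes\bP_0$;
\item[(iii)] if $m/J\to b>0$, $\varrho:=m/J$ and $\bM:=b^{-1}\,\bP_b\otimes\bP_b$.
\end{enumerate}

\paragraph{2.3 A conditional limit theorem.}
A sequence of vectors $\xi\in\mathbb N_0^J$ with $S_J=m$, given along any subsequence, is called \emph{regular with ends} $(\xi^+,\xi^-)$ if $\xi_j\to\xi_j^+$ and $\xi_{J+1-j}\to\xi_j^-$ for each $j$, and if for some fixed $K\in\mathbb N$
\begin{equation}\label{reg}
S_j\ge\jj^{1/10}-K,\qquad\xi_j\le K+\jj\qquad\text{for all }j\le J .
\end{equation}
The following result is our counterpart of Theorems 2.7 and 2.8 of \cite{abkv}.

\begin{theorem}\label{t24}
Let $\Phi_J$ be functions with $0\le\Phi_J\le C\Theta$. In case (iii) it suffices that $0\le\Phi_J\le CY_0^3$. Suppose that $\Phi$ is measurable and $\Phi_J(\xi)\to\Phi(\xi^+,\xi^-)$ for every regular sequence. Then
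\[
\varrho^{-1}\,\bE_{J,m}[\Phi_J]\to\int\Phi\,d\bM .
\]
\end{theorem}

\begin{proof}
In cases (i) and (ii) fix a large $s$. The first $l$ and the last $l$ coordinates of $\xi$ are asymptotically distributed according to $\bP_0\otimes\bP_0$. Given these coordinates, the rest is a bridge of length $J-2l$, to which \eqref{cc} or Lemma \ref{l21} applies. Hence, under $\varrho^{-1}\bP_{J,m}\{\,\cdot\,;\uS\ge-s\}$, the pair formed by $\xi$ and its reversal (both padded with zeros) converges weakly, total mass included, to
\[
\bM_s:=\bM_s^+\otimes\bM^-_{s+m},\qquad\text{respectively}\qquad\bM_s:=2\,\bM_s^+\otimes\bP_0 .
\]

Under the same measures the least $K$ in \eqref{reg} is tight. Indeed, the first inequality can fail only if $\jj^{1/10}>K-s$, and by Lemma \ref{l22} it then fails with mass at most $C_s(\jj+1)^{-6/5}$. The same lemma, with $j=0$ and $\ell=s$, bounds each moment of $Y_i\ge\xi_i$ uniformly in $i$. This takes care of the second inequality. Since $\Theta\le Y_0^3$, it also makes $\Phi_J$ uniformly integrable.

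Along subsequences, Skorohod's representation now realizes the normalized laws in such a way that the pair and $K$ converge almost surely. The resulting sequence is almost surely regular. Therefore
\[
\varrho^{-1}\bE_{J,m}[\Phi_J;\uS\ge-s]\to\int\Phi\,d\bM_s .
\]
Let $s\to\infty$, using $\bM_s\uparrow\bM$ and Corollary \ref{c23}.

In case (iii) no barrier is needed. The pair converges in law to $\bP_b\otimes\bP_b$, the moments of the $Y_i$ are bounded, and $\bP_{J,m}\{S_j\le bj/2\}\le e^{-cj}$ by Chernoff's inequality. So $K$ is tight, and the same argument applies.
\end{proof}

\paragraph{2.4 Poisson approximation for subset sums.}
Let $X_1,X_2,\ldots$ be independent with $0\le X_i\le c_i$, and let $X_i$ have a density bounded by $D_i$. We assume
\begin{equation}\label{sum}
D_1\le D_2\le\cdots,\qquad\sum_ic_i<\infty,\qquad\sum_i2^{-i}D_i<\infty .
\end{equation}
For $r\ge1$ let $\epsilon=(\epsilon_i)$ consist of independent uniform elements of $\{0,1\}^r$, independent of the $X_i$. Let $i_1<\cdots<i_r$ be the indices at which the span of $\epsilon_1,\ldots,\epsilon_i$ grows, and put $\mathcal D(\epsilon):=D_{i_1}\cdots D_{i_r}$. An $l$-dimensional subspace contains at most $2^l$ points of $\{0,1\}^r$. With $i_0=0$, given values of the indices thus have probability at most
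\[
\prod_{l=0}^{r-1}2^{-(r-l)(i_{l+1}-i_l-1)}\le C_r2^{-i_1-\cdots-i_r}.
\]
It follows that
\begin{equation}\label{dom}
\EE[\mathcal D(\epsilon)]<\infty .
\end{equation}

Take $r=1$. Given $\epsilon$, the sum $\sum_{i>M}\epsilon_iX_i$ almost surely has a continuous density. By \eqref{dom} for the shifted sequence, its unconditional density $g_M$ is bounded and continuous. For each $v\in\mathbb R$,
\[
W_M(v):=2^{-M}\sum_{\sigma\in\{0,1\}^M}g_M(v-\sigma\cdot X),\qquad \sigma\cdot X:=\sum_{i\le M}\sigma_iX_i,
\]
is therefore a non-negative martingale. Its limit is denoted by $W(v)$. We also write $\psi_\kappa(v):=(1-e^{-\kappa v})/\kappa$ and $\psi_0(v):=v$.

\begin{proposition}\label{p25}
The martingale $W_M(v)$ is bounded in every $L^r$. Let $M\to\infty$ and $0<\kappa\to\kappa_\infty\in[0,\infty)$. Let $f:\mathbb R\to[0,1]$ run through measurable functions with $f(0)=0$, such that $\kappa^{-1}2^Mf(v)\,dv$ converges weakly to a finite measure $\phi$ with finite support. Put
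\[
\Pi:=\prod_{\sigma\in\{0,1\}^M}(1-f(\sigma\cdot X)),\qquad\Lambda:=\int W\,d\phi .
\]
Then $\EE[1-\Pi]\le C2^M\int f$, and for every bounded measurable $\chi=\chi(X_1,\ldots,X_{m_0})$
\[
\kappa^{-1}\,\EE[\chi\,(1-\Pi)]\to\EE[\chi\,\psi_{\kappa_\infty}(\Lambda)].
\]
\end{proposition}

\begin{proof}
Let $0\le\chi\le1$ and $M\ge m_0$. Consider the random vectors
\[
A_\infty:=\sum_iX_i\epsilon_i,\qquad A_M:=\sum_{i\le M}X_i\epsilon_i,\qquad A_M':=A_M+\Big(\sum_{i>M}X_i^{(l)}\epsilon_{i,l}\Big)_{l\le r},
\]
where the $X^{(l)}$ are independent copies of $X$. Let $p_\infty,p_M,p_M'$ be the densities of the corresponding measures $\EE[\chi;A\in\cdot\mid\epsilon]$, with $p_M:=0$ for $M<i_r$.

All three are at most $\mathcal D(\epsilon)$. For the first two, condition on all variables except $X_{i_1},\ldots,X_{i_r}$, and note that their coefficient matrix has a non-zero integer determinant. In $A_M'$ each column $\epsilon_i$, $i>M$, is split into its coordinates. This can only enlarge the successive spans, so the bound persists.

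For almost every $\epsilon$ there is an $m_1$ such that each unit vector occurs twice among the $\epsilon_i$ with $m_0<i\le m_1$. The sum over these indices has a uniformly continuous density and is independent of $\chi$ and of all other terms. As the three vectors differ by $O(\sum_{i>M}c_i)$, it follows that $p_M\to p_\infty$ and $p_M'\to p_\infty$ uniformly.

By construction $\EE[\chi\prod_lW_M(v_l)]=\EE[p_M'(v_1,\ldots,v_r)]$. In view of \eqref{dom} this gives the first claim and
\[
\EE\Big[\chi\prod_{l\le r}W(v_l)\Big]=\EE[p_\infty(v_1,\ldots,v_r)].
\]
Let $N_r$ be the sum of $\prod_lf(\sigma^l\cdot X)$ over ordered $r$-tuples of distinct non-zero $\sigma^l\in\{0,1\}^M$, and let $N_r'$ be the part coming from linearly independent tuples. By dominated convergence
\[
\kappa^{-r}\EE[\chi N_r']=\EE\int p_M(v_1,\ldots,v_r)\prod_{l\le r}\kappa^{-1}2^Mf(v_l)\,dv_l\ \to\ \EE[\chi\Lambda^r].
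\]
Since $1-\Pi\le N_1=N_1'$, the identity in this display also yields the second claim.

A dependent tuple contains a maximal independent one, of size $r'<r$, whose span contains a further non-zero $0$--$1$ vector. There are at most $2^{r'}$ such vectors. There is none if every element of $\{0,1\}^{r'}$ occurs as a column of the independent tuple, because a linear form with values $0,1$ on the whole cube is zero or a coordinate. Bounding the superfluous factors $f$ by one, we get
\[
\EE[N_r-N_r']\le C\sum_{1\le r'<r}\kappa^{r'}\,\EE\big[\mathcal D(\epsilon);\ \{\epsilon_1,\ldots,\epsilon_M\}\ne\{0,1\}^{r'}\big]=o(\kappa).
\]

If $\kappa_\infty=0$, the last claim follows from $N_1-N_2/2\le1-\Pi\le N_1$. Otherwise we have $\EE[\chi N_r]\to\EE[\chi(\kappa_\infty\Lambda)^r]$. Since $N_r^2\le N_1^{2r}\le C_r\sum_{l\le2r}N_l$, the $N_r$ are bounded in $L^2$, so the convergence extends to $\chi1_{\{\Lambda\le a\}}$ in place of $\chi$. By Bonferroni's inequalities $\Pi$ lies between consecutive partial sums of $\sum_{r\ge0}(-1)^rN_r/r!$. Hence $\EE[\chi\Pi;\Lambda\le a]\to\EE[\chi e^{-\kappa_\infty\Lambda};\Lambda\le a]$. Let $a\to\infty$.
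\end{proof}

\section{Proof of theorems}

Assumptions A1 and A2 are in force throughout. We use the Poisson model for prime factors, compare \cite{ar}. Let $c_M$ be Mertens' constant. For $X>e^{-c_M}$ let $\fp(X)$ be the least prime $p$ with $\sum_{p'\le p}1/p'\ge c_M+\log X$. Then $\{\fp=p\}$ has measure $1/p$ under $dX/X$, and by the prime number theorem
\begin{equation}\label{pnt}
|\log\fp(X)-X|\le Ce^{-c\sqrt X}.
\end{equation}
Take a Poisson process with intensity $dX/X$ on $(e^{-c_M},2L]$. Let $\mathbf a$ be the product of the points of an independent Poisson process on the prime powers $p^i$, $i\ge2$, with intensity $1/(ip^i)$. Both $\log\mathbf a$ and its number of divisors $\tau(\mathbf a)$ have all moments. Put
\[
\bn:=\mathbf a\prod_X\fp(X).
\]
The exponents of the primes in $\bn$ are independent, and $\PP\{d\text{ divides }\bn\}\le1/d$. Up to $O(L^{-10})$ in total variation, $\bn$ takes each $y^2$-smooth value $n$ with probability $1/(c_yn)$, where $c_y:=\prod_{p\le y^2}(1-1/p)^{-1}\sim2e^\gamma L$.

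Let $U$ be the maximum of $L^{-10}$ and an independent uniform variable on $(0,1)$. Define
\[
D^*:=\log\frac{xU}{yz},\qquad I_1:=(L,L+\eta],\qquad I_2:=I_1+D^* .
\]
Eventually both intervals lie in $[L/2,\infty)$. Let $\tau_1$ be the number of divisors $d$ of $\bn$ with $\log d\in I_1$, and let $\tau_2$ be $\tau_1$ plus the corresponding number for $I_2$. Let $\omega$ be Buchstab's function, with $\omega=0$ on $(-\infty,1)$ and $\omega(\infty)=e^{-\gamma}$, and put
\[
h_1^*(s):=e^\gamma\,\omega\Big(\frac{w-s}2\Big),\qquad h_2^*(s):=\frac{2e^\gamma}w\,1_{\{w-2<s<w\}} .
\]

\begin{lemma}\label{l31}
There are functions $0\le h_1,h_2\le C$ of $(\bn,U)$ such that for every $\varphi:\mathbb N_0\to[0,1]$
\[
\frac1x\sum_{n\le x}\varphi(\tau(n;y,z))=(1+o(1))\,\EE[h_1\varphi(\tau_1)+h_2\varphi(\tau_2)]+O(L^{-10}).
\]
Moreover $h_i-h_i^*(L^{-1}\log\bn)\to0$, uniformly as long as $L^{-1}\log\bn$ stays in a compact set not containing $w-2$ or $w$. If $w=\infty$, then $h_2\to0$ uniformly.
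\end{lemma}

\begin{proof}
Let $N(v)$ count the integers in $(1,v]$ without prime factors up to $y^2$. The integers $n$ which are not $y^2$-smooth give the first term, with $h_1:=c_y\bn N(x/\bn)/x$. The claims on $h_1$ follow from $N(v)=0$ for $v\le y^2$ and the classical estimate \cite[Chapter III.6]{t3}
\[
N(v)=\frac{v\,\omega(\log v/(2L))-y^2}{2L}+O\Big(\frac v{L^2}\Big),\qquad v\ge y^2 .
\]

Let $P:=\exp\sqrt L$. All but $O(xL^{-10})$ integers $n\le x$ exceed $xL^{-10}$, have $P$-smooth part at most $\exp(L^{3/4})$ and have no repeated prime factor above $P$. For these, $\sum_{p\mid n,\,p>P}\log p\sim\log x$, and this sum never exceeds $\log x$. So, up to the admitted errors, the $y^2$-smooth integers contribute
\[
\frac1{x\log x}\sum_{n'\ y^2\text{-smooth}}\ \sum_{P<p\le\min(y^2,x/n')}\varphi(\tau(pn';y,z))\log p .
\]
If $p\nmid n'$, passing to complementary divisors shows
\[
\tau(pn';y,z)=\tau(n';y,z)+\#\{d\mid n':pn'/z\le d<pn'/y\},
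\]
and the terms with $p\mid n'$ are negligible. With Chebyshev's function $\vartheta$, the number $(n'/x)\log p$ is the length of the set of $U>0$ such that $\vartheta(p-1)<xU/n'\le\vartheta(p)$. On this set $pn'=xU(1+O(L^{-20}))$. We discard $U\le L^{-10}$ and replace $pn'$ by $xU$. This matters only if $U=1+O(L^{-20})$, or if the logarithm of a divisor of $n'$ is within $O(L^{-20})$ of an endpoint of $I_2$. For $n'=\bn$ the latter has probability $O(L^{-20})$. We arrive at the second term, with
\[
h_2:=\frac{c_y}{\log x}\,1_{\{\vartheta(P)<xU/\bn\le\vartheta(y^2)\}} .\qedhere
\]
\end{proof}

Next we introduce the environment. Let $\Delta:=\eta$ if $\eta\to\infty$, and $\Delta:=1$ otherwise. Write $\log_2(2L/\Delta)=J+\theta_0$ with $J\in\mathbb N$ and $0\le\theta_0<1$, and let $j_0:=\lfloor J/2\rfloor$. We cut $(\Delta,2L]$ into the blocks
\[
B_j:=(2^{1-j}L,2^{2-j}L]\quad(1\le j<j_0),\qquad B_j:=(2^{J-j}\Delta,2^{J-j+1}\Delta]\quad(j_0<j\le J),
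\]
and the interval $B_{j_0}$ between them. Thus $B_j\subset(2^{-j}L,2^{3-j}L]$. The number of points in $B_j$ may be written as $\xi_j+\zeta1_{\{j=j_0\}}$, with independent Poisson variables $\xi_j$ of mean $\log2$ and $\zeta$ of mean $\theta_0\log2$. Given $(\xi,\zeta)$, the points are independent with densities proportional to $1/X$ on their blocks. By \eqref{pnt} a point $X$ of $B_j$ satisfies, for every interval $I$,
\begin{equation}\label{conc}
\PP\{\log\fp(X)\in I\}\le C(|I|+\varepsilon_j)\,2^j/L,\qquad\varepsilon_j:=\exp(-c\,2^{(J-j)/2}).
\end{equation}
The total number $\nu$ of points in the blocks is Poisson with mean $T:=\log(2L/\Delta)$. Given $\nu$ and $\zeta$, the vector $\xi$ has law $\bP_{J,\nu-\zeta-J}$. We put
\[
\kappa:=2^\nu u=2^{\nu-k_0}\ge 2^{-3J}.
\]

Let $\bn_l$ be the product of $\mathbf a$ and the primes $\fp(X)$ of all points which are at most $\Delta$ or lie in the last $l$ blocks. Let $\nu(l)$ be the number of points in these blocks. Let $Z$ be the sum of $\Delta^{-1}\log\bn_0$ and the least number of intervals of length $\eta$ covering $\{\log d:d\mid\bn_0\}$. This number is at most $\min(\tau(\bn_0),1+\eta^{-1}\log\bn_0)$, so each moment of $Z$ is bounded. In particular
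\begin{equation}\label{seed}
\PP\{\log\bn_0>L/8\}\le C2^{-5J}.
\end{equation}

\begin{lemma}\label{l32}
If $\nu\le10J$, then $\PP\{\tau_2\ge1\mid\xi,\zeta\}\le C^{1+\zeta}\min(\Theta,\kappa Y_0^2)$.
\end{lemma}

\begin{proof}
By \eqref{seed} and $\Theta\ge2^{-J}$ we may assume $\log\bn_0\le L/8$. The logarithms of the primes from the blocks after the $j$-th sum to at most
\[
CL\min\big(2^{-j}(Y_j+\zeta),\ 2^{-j/2}(Y_0+\zeta),\ 2^{-j}\nu\big).
\]
Let $j_*$ be the least $j\ge0$ for which this is at most $L/8$. Then
\begin{equation}\label{jstar}
2^{j_*}\le C(1+\zeta)^2Y_0^2,\qquad 2^{j_*}\le CJ,
\end{equation}
and the second inequality gives $\varepsilon_j\le C\eta$ for $j\le j_*$. Every divisor of $\bn$ is a divisor of $\bn_0$ times the product of $\fp(X)$ over a set of points from the blocks. If its logarithm is at least $L/2$, the set contains a point of the first $j_*$ blocks. We apply \eqref{conc} to such a point, conditionally on everything else. Summing over at most $2^\nu$ sets gives the bound $C\,\EE[Z]2^{j_*}\kappa$.

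Now let $j\ge j_*$. The first $j$ blocks have at most $2^{j+S_j+\zeta}$ subsets. To be extendable to a divisor counted by $\tau_2$, a subset must have its logarithmic sum in one of two intervals of length $CZL2^{-j}(Y_j+\zeta)$. In the same way this gives the bound $C2^{S_j+\zeta+j_*}(Y_j+\zeta)$. For $j<j_*$ this bound is trivial, since $S_j\ge-j$. Now use \eqref{jstar}.
\end{proof}

Fix $t\in[0,1)$, with $t=0$ unless $\eta\to0$, and let $0^0=1$. For $n\in\mathbb N$ and $i=1,2$ define
\[
R_{n,i}(v):=\sum_{i'\le i}\#\{d\mid n:v+\log d\in I_{i'}\},\qquad\mathcal L_i(n):=\frac1\eta\int\big(1-t^{R_{n,i}(v)}\big)\,dv,
\]
and $V_{i,l}:=2^{-\nu(l)}\mathcal L_i(\bn_l)$. In the next two lemmas we condition on $(\xi,\zeta)$. We assume that $\zeta$ is fixed, that $\xi$ runs through a regular sequence with ends $(\xi^+,\xi^-)$, and that $\kappa\to\kappa_\infty\in[0,\infty)$. We choose $m_J\to\infty$ with $m_J\le J/3$, so slowly that $\xi_j=\xi_j^+$ for all $j\le m_J$.

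\begin{lemma}\label{l33}
We have $V_{i,J-m_J}\le4Z$, and $V_{i,J-m_J}$ converges in law to a variable $V_i$. Its law depends only on $t$, $\xi^-$ and the limits in A2. If $\eta\to0$, then $V_i=i(1-t)V$ with $V:=\lim_l2^{-\nu(l)}\tau(\bn_l)$.
\end{lemma}

\begin{proof}
For a prime $p$ the function $R_{np,i}$ lies between the maximum and the sum of $R_{n,i}$ and $R_{n,i}(\cdot+\log p)$. Hence, with $E:=\{R_{n,i}>0\}$,
\begin{equation}\label{over}
0\le2\mathcal L_i(n)-\mathcal L_i(np)\le\eta^{-1}|E\cap(E-\log p)| .
\end{equation}
So $V_{i,l}$ decreases in $l$, and $V_{i,0}\le4Z$.

Add the points one by one, starting from the last block. When $\nu'$ of them have been added, $E$ is covered by at most $2^{\nu'+1}Z$ intervals of length $2\eta$. If the next point belongs to $B_j$, then by \eqref{conc} and \eqref{over} the expected decrease of $2^{-\nu'}\mathcal L_i$ is at most $C2^{\nu'}(\eta+\varepsilon_j)2^j/L$. The numbers $2^{\nu'}$ belonging to $B_j$ sum to at most $2^{\nu(J-j+1)}$, and
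\[
\nu(J-j+1)\le\nu-(j-1)-S_{j-1},\qquad \nu(l+1)\le\zeta+(l+1)(K+l).
\]
Consequently
\[
\EE[V_{i,l}-V_{i,J-m_J}]\le C\kappa\sum_{m_J\le j<J-l}2^{-S_j}+C\sum_{l'\ge l}2^{(l'+1)(K+l')}e^{-c2^{l'/2}} .
\]
By \eqref{reg} this vanishes if first $J$ and then $l$ tends to infinity. It thus suffices to show that for fixed $l$ the $V_{i,l}$ converge, on a common probability space. Then $V_i$ is the decreasing limit of these limits.

Eventually the points of the last $l$ blocks, divided by $\Delta$, have a fixed law determined by $\xi^-$. By A2, $D^*/\Delta$ has a limit in $(-\infty,\infty]$. If $\Delta=1$, this limit is infinite or has no atoms, and $\bn_l$ may be taken to be a fixed random integer. We distinguish three cases.

If $\eta\to0$, the finitely many intervals making up $R_{\bn_l,i}$ are almost surely disjoint eventually. Then $\mathcal L_i(\bn_l)=i(1-t)\tau(\bn_l)$.

If $0<\eta_\infty<\infty$, note that $\mathcal L_i(\bn_l)$ is continuous in $(\eta,D^*)$ and does not depend on $D^*$ for large $D^*$.

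If $\eta\to\infty$, obtain the points below $\Delta$ by scaling a fixed Poisson process with intensity $dX/X$ on $(0,1]$. By \eqref{pnt} the set $\{\eta^{-1}\log d:d\mid\bn_l\}$ converges in probability, in the Hausdorff metric, to the compact set of subset sums of the scaled configuration. The measure of the sum of a compact set and one or two unit intervals is continuous in the set and in the position of the intervals. This gives the claim.
\end{proof}

Given $\xi^+$, let $X_1,X_2,\ldots$ list independent points block by block, $\xi_j^+$ of them having density $1/(X\log2)$ on $(2^{1-j},2^{2-j}]$. If $X_i$ belongs to block $j$, put $D_i:=2^j$ and $c_i:=2^{2-j}$. Block $j$ contributes at most $2^{1-S_{j-1}}$ to $\sum2^{-i}D_i$, so \eqref{reg} implies \eqref{sum}. Thus $W$ is defined. With $V_1,V_2$ independent of $(X_i)$ let
\[
\Sigma:=\sum_iX_i,\qquad\Lambda_1:=V_1W(1),\qquad\Lambda_2:=\tfrac12V_2\big(W(1)+W(w-1)\big),
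\]
where $\Lambda_2:=0$ if $w=\infty$.

\begin{lemma}\label{l34}
For $i=1,2$,
\[
\kappa^{-1}\,\EE[h_i(1-t^{\tau_i})\mid\xi,\zeta]\to\EE[h_i^*(\Sigma)\,\psi_{\kappa_\infty}(\Lambda_i)].
\]
\end{lemma}

\begin{proof}
For $i=2$ and $w=\infty$ the limit is zero by Lemmas \ref{l31} and \ref{l32}. We exclude this case. Realize the points of the first $m_J$ blocks as $LX_1,\ldots,LX_M$, and let $\bn':=\bn_{J-m_J}$. These points exceed $\sqrt L$, while $2^\nu$ and $\EE[\tau(\bn')]$ are $L^{O(1)}$. By \eqref{pnt} and a union bound, the following hold outside an event of probability $O(\exp(-cL^{1/4}))=o(\kappa)$: their primes are distinct and do not divide $\bn'$, and replacing $\log\fp(LX_l)$ by $LX_l$ moves no divisor across an endpoint of $I_1$ or $I_2$. Then
\[
t^{\tau_i}=\prod_{\sigma\in\{0,1\}^M}(1-f(\sigma\cdot X)),\qquad f(v):=1-t^{R_{\bn',i}(Lv)} .
\]
By \eqref{seed} and \eqref{reg} we may also assume $f(0)=0$.

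The function $f$ is independent of $(X_l)$, and $\kappa^{-1}2^M\int f=V_{i,J-m_J}$. Also $L^{-1}\log\bn'\to0$ in probability. Using Lemma \ref{l33} and Skorohod's representation, we may assume that both quantities converge almost surely. Then $\kappa^{-1}2^Mf(v)\,dv$ tends to the mass $V_1$ at the point $1$ if $i=1$. If $i=2$, it tends to masses $V_2/2$ at $1$ and at $w-1$. Indeed, for $w>2$ the function $f$ is eventually the sum of two translates with disjoint supports, and for $w=2$ the two points coincide.

For fixed $m_0$, eventually $L^{-1}\log\bn$ is within $2\sum_{l>m_0}c_l$ of $X_1+\cdots+X_{m_0}$, whatever the values of the $X_l$. By Lemma \ref{l31}, $h_i$ is then enclosed, up to $o(1)$, between two bounded functions of $X_1,\ldots,X_{m_0}$. Since $\Sigma$ has a density, these may be chosen to tend to $h_i^*(\Sigma)$ almost surely as $m_0\to\infty$. Apply Proposition \ref{p25} to both functions, conditionally on $(\bn',U)$, and let $m_0\to\infty$. Finally integrate over $(\bn',U)$, which is justified by the bound $\kappa^{-1}\EE[1-\Pi\mid\bn',U]\le CV_{i,J-m_J}\le CZ$.
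\end{proof}

We now average over the environment. If $\eta_\infty>0$, then $k_0=J+O(1)$, and we take $\varrho:=1/J$ and $\bM$ from case (i) of Section 2.2. If $\eta\to0$, then $k_0-J=bJ+O(1)\to\infty$. We then take $\varrho:=b$, and $\bM$ from case (ii) if $b_\infty=0$, or from case (iii) with parameter $b_\infty$ otherwise. With $t=0$ define the measure $\fm_0$ on $(0,\infty)$ by
\begin{equation}\label{m0}
\fm_0(A):=\sum_{i=1}^2\int\EE\big[h_i^*(\Sigma);\ \Lambda_i\in A\big]\,\bM(d\xi^+,d\xi^-).
\end{equation}
Further let
\[
P_k(t):=\EE[h_1(1-t^{\tau_1})+h_2(1-t^{\tau_2})\mid\nu=k].
\]

\begin{lemma}\label{l35}
\begin{enumerate}
\item[(a)] If $2^{k-k_0}\to\kappa_\infty\in(0,\infty)$, then
\[
\varrho^{-1}P_k(t)\to\int\big(1-e^{-(1-t)\kappa_\infty v}\big)\,\fm_0(dv).
\]
\item[(b)] If $k-k_0\to-\infty$ and $k/J\to\log4$, then $2^{k_0-k}P_k(0)$ tends to a finite number $c(w)$ depending only on $w$.
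\item[(c)] For $k\le10J$ we have $P_k(0)\le C2^{k-k_0}$. If also $k\ge3J/4$, then for $0<\alpha<1$
\[
P_k(0)\le C_\alpha\,\varrho\,(1+|k-k_0|)\min\big(1,2^{\alpha(k-k_0)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\nu=k\le10J$, the variable $\zeta$ is binomial with mean at most $10$. So each of its exponential moments is bounded, and the event $\zeta>J/4$ is negligible. Given also $\zeta$, the law of $\xi$ is $\bP_{J,m}$ with $m=k-\zeta-J$, and $1+m^+\le C\varrho J(1+|k-k_0|)$. Hence (c) follows from Lemma \ref{l32}, from $\bE_{J,m}[Y_0^2]\le C$ and from Corollary \ref{c23}.

For (a) fix $\zeta$. If $\eta_\infty>0$, pass to a subsequence on which $m$ is constant. By Lemmas \ref{l32} and \ref{l34}, Theorem \ref{t24} applies to
\[
\Phi_J(\xi):=\sum_{i=1}^2\EE[h_i(1-t^{\tau_i})\mid\xi,\zeta].
\]
In view of the last statement of Lemma \ref{l33} it gives the asserted limit, which depends neither on $\zeta$ nor on the subsequence. The bound $\varrho^{-1}\bE_{J,m}[\Phi_J]\le C^{1+\zeta}$ allows us to average over $\zeta$.

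In (b) necessarily $\eta\to0$. Argue in the same way with $\Phi_J/\kappa\le C^{1+\zeta}Y_0^2$, using case (iii) with parameter $\log4-1$.
\end{proof}

Let $p(k):=e^{-T}T^k/\Gamma(k+1)$ and $\lambda:=k_0/T$, so that $\lambda\to2^\beta>1$. Tilting the law of $\nu$ by $\lambda^\nu$ gives the Poisson law with mean $k_0$. Therefore
\begin{equation}\label{tilt}
p(k)\le C\,p(k_0)\lambda^{k_0-k}\quad(k\ge0),\qquad p(k)\sim p(k_0)\lambda^{k_0-k}\quad(k-k_0=O(1)).
\end{equation}
By Stirling's formula there is a $c_*>0$, depending only on $\eta_\infty$ and $b_\infty$, such that
\begin{equation}\label{stir}
\varrho\,p(k_0)\sim c_*\begin{cases}b\,L^{-G(b)}(\log L)^{-1/2},&\eta_\infty=0,\\ u^\delta(\log(1/u))^{-3/2},&\eta_\infty>0 .\end{cases}
\end{equation}
The measure announced in the introduction is $\fm:=c_*\fm_0$. The error $O(L^{-10})$ in Lemma \ref{l31} is small compared with \eqref{stir} and with $\eta$, and will be ignored.

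The last lemma is needed only for Theorem \ref{th4}.

\begin{lemma}\label{l36}
If $1\le\beta<2$, then for every fixed $a\ge0$
\[
\PP\{\tau_2\ge2,\ \nu\le k_0-a\}\le\big(Ce^{-ca}+o(1)\big)\,p(k_0).
\]
\end{lemma}

\begin{proof}
Here $\Delta=1$ and $p(k_0)=L^{-Q(2^\beta)+o(1)}\ge L^{-3}$. Let $l:=\lceil3\log_2J\rceil$, so that $\varepsilon_j\le C\eta$ for $j\le J-l$ and $\EE[\tau(\bn_l)^2]\le CJ^9$. By Markov's inequality we may assume $\log\bn_l\le L/8$.

Let $\mathcal E$ be the event that $\bn_l$ has divisors $d,d'$ with $0<\log(d'/d)\le\eta$ or $|\log(d'/d)-D^*|\le\eta$. In the first alternative we may take $d,d'$ coprime, so its probability is at most
\[
\sum_d\PP\{d\text{ divides }\bn_l\}\sum_{d<d'\le de^\eta}\frac1{d'}\le2\eta\,\EE[\tau(\bn_l)].
\]
Integrating over $U$ bounds the probability of the second by $2\eta\,\EE[\tau(\bn_l)^2]+L^{-10}$. Given $\bn_l$ and $U$, an integer $d$ divides $\bn/\bn_l$ with probability at most $1/d$, so $\tau_2\ge1$ has probability at most $C\eta\,\tau(\bn_l)$. By the Cauchy--Schwarz inequality
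\[
\PP\{\mathcal E,\ \tau_2\ge1,\ \log\bn_l\le L/8\}\le C\eta^{3/2}J^9=o(p(k_0)).
\]
Indeed, $Q(v)<\frac32(v\log2-1)$ holds for $v=2$ and $v=4$, hence by convexity on $[2,4]$.

Off $\mathcal E$, two divisors counted by $\tau_2$ come from sets of points which first differ in some block $j\le J-l$. There are at most $4^\nu2^{1-j-S_{j-1}}$ such pairs of sets. Choose a point of $B_j$ belonging to just one of the sets, and a point of the other set in the first $j_*$ blocks, with $j_*$ as in Lemma \ref{l32}. Fix everything else, including the two divisors of $\bn_0$ and the intervals to be hit. Then the logarithms of both primes are confined to intervals of length $2\eta$. By \eqref{conc} and \eqref{jstar} the probability of this case, given $(\xi,\zeta)$, is at most $C^{1+\zeta}Y_0^2\kappa^2\sum_j2^{-S_j}$. Fix $\alpha\in(\beta-1,1)$. Interpolating with Lemma \ref{l32}, we obtain the bound
\begin{equation}\label{two}
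C^{1+\zeta}\,Y_0^2\,\kappa^{1+\alpha}\sum_{0\le j<J}2^{-\alpha S_j}.
\end{equation}

Let $\EE'$ refer to the measure under which the means of the $\xi_j$ and of $\zeta$ are multiplied by $\lambda$. On $\{\nu=k\}$ the original measure has density $e^{(\lambda-1)T}\lambda^{-k}\le C\sqrt J\,p(k_0)\lambda^{k_0-k}$ with respect to it. Since $\alpha<2(1-2^{-\alpha})$ and $\lim\lambda\ge2$,
\[
\EE'[2^{-\alpha S_1}]=2^{\alpha-\lambda(1-2^{-\alpha})}\le e^{-c}.
\]
The further weight $C^\zeta2^{-\alpha S_j}$ keeps the variables independent and Poisson, and changes their means by bounded factors. After this change $\nu=k$ has probability $O(J^{-1/2})$, and $Y_0^2$ has bounded conditional mean given $\nu=k\le k_0$. Thus
\[
\EE'[C^\zeta Y_0^22^{-\alpha S_j};\nu=k]\le C'e^{-cj}J^{-1/2}.
\]
The expectation of \eqref{two} on $\{\nu=k\}$ is therefore at most $Cp(k_0)(\lambda2^{-1-\alpha})^{k_0-k}$. Sum over $k\le k_0-a$.
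\end{proof}

\paragraph{Proof of Theorems \ref{th1} and \ref{th3}.}
By Lemma \ref{l31} we have to evaluate $\sum_kp(k)P_k(0)$. Here $\beta<1$. By \eqref{tilt} and the first bound in Lemma \ref{l35}(c), the terms with $k<3J/4$ or $k>10J$ contribute $O(e^{-cJ}p(k_0))=o(\varrho\,p(k_0))$. By the second bound, with $\beta<\alpha<1$, the other terms are at most $C\varrho\,p(k_0)e^{-c|k-k_0|}$. Along any subsequence on which $k_0$ tends to some $\theta$ modulo one, Lemma \ref{l35}(a) and dominated convergence give
\[
\frac{H(x,y,z)}{x\,\varrho\,p(k_0)}\to\frac{F(\theta)}{c_*}<\infty .
\]
By \eqref{ford} and \eqref{stir} the limit is positive. Now
\begin{equation}\label{conv}
F(\theta)=\int v^\beta g(\theta-\log_2v)\,\fm(dv),\qquad g(\theta):=\sum_{k\in\mathbb Z}2^{\beta(\theta-k)}\big(1-e^{-2^{k-\theta}}\big),
\end{equation}
and $g$ is positive, continuous and periodic. Hence $0<\int v^\beta\fm(dv)<\infty$, and $F$ is finite, positive and continuous everywhere. Both theorems follow from \eqref{stir}. \qed

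\paragraph{Proof of Theorem \ref{th2}.}
Let $p'(k)$ be defined like $p(k)$ with $2T$ in place of $T$, and let $P^*:=\sum_{k\le k_0}p'(k)$. Then $p(k)2^{k-k_0}=2\eta\,p'(k)$. We have $\liminf k_0/(2T)\ge1$ and $p'(k-1)/p'(k)=k/(2T)$. It follows that $p'(k_0)=o(P^*)$, and that under the weights $p'(k)/P^*$, $k\le k_0$, both $k_0-k\to\infty$ and $k/(2T)\to1$ in probability. Note that $2T/J\to\log4$. By Lemma \ref{l35}(b) and (c) the terms with $k\le k_0$ contribute $(2c(w)+o(1))\eta P^*$ to $H/x$. By \eqref{tilt} the others contribute $O(p(k_0))=o(\eta P^*)$.

For $k\sim2T$ we have $p'(k)\sim L^{-2}(2\log L)^k/k!$, and the latter weights, restricted to $k\le k_0$, concentrate on such $k$ as well. This proves the theorem up to the factor $2c(w)$. Comparing with \eqref{ten} along a sequence with $b=1$, $z\le\sqrt x$ and the same $w$ shows $2c(w)=1$. \qed

\paragraph{Proof of Theorem \ref{th4}.}
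Let
\[
P_{k,r}:=\EE[h_11_{\{\tau_1=r\}}+h_21_{\{\tau_2=r\}}\mid\nu=k],
\]
so that $\sum_{r\ge1}t^rP_{k,r}=P_k(0)-P_k(t)$. If $2^{k-k_0}\to\kappa_\infty\in(0,\infty)$, then Lemma \ref{l35}(a) and the continuity theorem for generating functions give
\[
\varrho^{-1}P_{k,r}\to\int\frac{(\kappa_\infty v)^r}{r!}e^{-\kappa_\infty v}\,\fm_0(dv).
\]
In $\sum_kp(k)P_{k,r}$ the terms with $|k-k_0|\ge a$ contribute at most $(Ce^{-ca}+o(1))\varrho\,p(k_0)$. For $\beta<1$ this was shown above, because $P_{k,r}\le P_k(0)$. For $1\le\beta<2$ and $r\ge2$ it follows from \eqref{tilt} and Lemma \ref{l36}, since then $\varrho\asymp1$. Hence $H_r/(x\varrho\,p(k_0))\to F_r(\theta)/c_*<\infty$ whenever $k_0\to\theta$ modulo one.

As $0<\beta<r$, formula \eqref{conv} holds for $F_r$ with a positive, continuous and periodic kernel $g_r$. So it remains to see that $\fm\ne0$. For $\beta<1$ we know this already. For $\beta\ge1$ the measure $\bM$ is a multiple of $\bP_{b_\infty}\otimes\bP_{b_\infty}$. Since $\sum p^{-2}<\infty$, almost surely only finitely many primes are repeated in the $\bn_l$, and thus $V>0$. With positive probability
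\[
\xi_1^+=0,\qquad\xi_2^+=1,\qquad\sum_{j>2}\xi_j^+2^{2-j}<1/2 .
\]
Then $\Sigma<3/2$, so that $h_1^*(\Sigma)+h_2^*(\Sigma)>0$. Moreover $\EE[W(1)]=W_0(1)>0$, because $X_1$ has a density bounded below on $(1/2,1]$ and the other points sum to less than $1/2$. By \eqref{m0} the measure $\fm$ is not zero. \qed

\paragraph{Proof of Corollary \ref{cor}.}
Let $s_n:=2\pi n/\log2$. The Fourier coefficients of $g\log2$ and $g_1\log2$ are $-\Gamma(-\beta+is_n)$ and $\Gamma(1-\beta+is_n)$. Those of $(g_1-\beta g)\log2$ are therefore $is_n\Gamma(-\beta+is_n)$. For $n\ne0$ and $1/2<\beta<1$,
\[
|s_n\Gamma(-\beta+is_n)|\le|\Gamma(1-\beta+is_n)|\le|\Gamma(\tfrac12+is_n)|\le\sqrt{2\pi}\,e^{-\pi|s_n|/2}.
\]
The sum of these bounds is below $3.3\cdot10^{-6}$, while $-\Gamma(-\beta)>3.54$. Hence $|g_1-\beta g|\le9.5\cdot10^{-7}g$, and by \eqref{conv} the same inequality holds for $F_1$ and $F$. \qed

\end{document}
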